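\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\al}{\langle\alpha\rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Ri}{\mathrm{Ri}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
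\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\QED}{\mbox{}\hfill$\Box$\medskip}
\newcommand{\Proof}{\noindent{\bf Proof.} }

\begin{document}

\title{A polynomial threshold for the three-dimensional\\ stability of Burgers vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gallay and Maekawa proved that the Burgers vortex is asymptotically stable
under three-dimensional perturbations at every Reynolds number. Their argument
allows a transient amplification that is at least exponential in the Reynolds
number, and gives a correspondingly small basin of attraction. We show that the
amplification is bounded by a fixed power of the Reynolds number, and that all
perturbations smaller than a fixed negative power decay. The function spaces
and the decay rate are those of the original theorem. An explicit example shows
that a power law for the amplification cannot be avoided. The proof combines a
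balance of wave action for the Kelvin waves of the core with estimates for
viscous critical layers in Sobolev spaces of variable order.
\end{abstract}

\section{Introduction}\label{sec.intro}

The Burgers vortex \cite{Bu} is a Gaussian column of vorticity which is kept
from spreading by an axisymmetric strain. After rescaling it depends on one
parameter, the circulation Reynolds number $|\alpha|$. It serves as a model for
the intense filaments of turbulent flows, so the relevant regime is
$|\alpha|\gg1$, and one wants to know how large a perturbation the vortex can
withstand in that limit.

For {\em two-dimensional} perturbations this is well understood. Stability was
proved by Giga and Kambe \cite{GK} for small $\alpha$ and by Gallay and Wayne
\cite{GW1} for all $\alpha$. Fast rotation even improves the stability
estimates \cite{LWZ,Ga}.

For {\em three-dimensional} perturbations, stability is due to Gallay and Wayne
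\cite{GW2} when $\alpha$ is small, and to Gallay and Maekawa \cite{GM} in
general. The proof in \cite{GM} waits until the strain has made the
perturbation nearly independent of the axial variable. In the meantime it uses
a bound of the form $e^{C\alpha^2t}$, which an energy estimate would only
improve to $e^{C|\alpha|t}$. The resulting basin of attraction is at best
exponentially small. The related works \cite{MMP,BGH} also treat the
circulation as fixed. Computations show that substantial transient growth does
occur \cite{SR,AB}, but they find no unstable mode of the Gaussian column
\cite{FSJ}. Without viscosity and strain, the absence of exponential growth is
a theorem of Gallay and Smets \cite{GS1,GS2}. We prove here that for the
Burgers vortex itself the growth is at most polynomial in $\alpha$.

We use the setting of \cite{GM}. The viscosity and the strain rate equal one,
the strain is $Mx$ with $M={\rm diag}(-\frac12,-\frac12,1)$, and
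$x=(x_h,x_3)$, $r=|x_h|$. The vortex has vorticity $\alpha G$ and velocity
$\alpha U^G$, where
\[
  G=g(r)e_3,\quad U^G=r\Omega(r)e_\theta,\qquad
  g=\frac{e^{-r^2/4}}{4\pi},\quad \Omega=\frac{1-e^{-r^2/4}}{2\pi r^2}.
\]
A perturbation $\omega$ of the vorticity, with Biot--Savart velocity $u$, solves
\begin{equation}\label{eq.omega}
  \partial_t\omega+(u,\nabla)\omega-(\omega,\nabla)u=(L-\alpha\Lambda)\omega,
  \qquad\nabla\cdot\omega=0,
\end{equation}
where $L=\Delta-(Mx,\nabla)+M$ and
$\Lambda\omega=(U^G,\nabla)\omega-(\omega,\nabla)U^G+(u,\nabla)G-(G,\nabla)u$.
Let $L^2(m)$ be the $L^2$ space on $\R^2$ with weight $(1+\frac{r^2}{4m})^m$,
or $e^{r^2/4}$ if $m=\infty$, and let $L^2_0(m)$ be its subspace of functions
with zero mean. We set
\[
  X(m)=BC(\R;L^2(m)),\qquad \X(m)=X(m)\times X(m)\times BC(\R;L^2_0(m)),
\]
with the supremum norm in $x_3$. The zero mean condition only fixes the
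circulation of the limiting vortex \cite[Lemma~1.1]{GM}.

Theorem~1.2 of \cite{GM} states that, for $m>2$, data of size at most
$\delta(\alpha,m)$ in $\X(m)$ give global solutions bounded by
$C(\alpha,m)\|\omega_0\|e^{-t/2}$. With $\al=2+|\alpha|$, our main result is:

\begin{thm}\label{thm.main}
There is an absolute constant $p$ with the following property. For each
$m\in(2,\infty]$ there exists $C_m\ge1$ such that, for all $\alpha\in\R$ and
all divergence-free $\omega_0\in\X(m)$ with
\[
  \|\omega_0\|_{\X(m)}\le C_m^{-1}\al^{-p},
\]
Eq.~\eqref{eq.omega} has a unique solution $\omega\in L^\infty(\R_+;\X(m))$
with initial data $\omega_0$ which is continuous in time locally uniformly in
$x_3$. It satisfies
\begin{equation}\label{est.main}
  \|\omega(t)\|_{\X(m)}\le C_m\al^{p}\,\|\omega_0\|_{\X(m)}\,e^{-t/2},
  \qquad t\ge0 .
\end{equation}
\end{thm}

No symmetry, axial decay or extra regularity is assumed. Up to the value of
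$p$, the dependence on $\alpha$ in \eqref{est.main} is the true one:

\begin{prop}\label{prop.lower}
For large $|\alpha|$, Eq.~\eqref{eq.omega} has nonzero solutions with
arbitrarily small data such that
$\sup_t\|\omega(t)\|_{\X(m)}\ge c|\alpha|^{1/3}\|\omega_0\|_{\X(m)}$.
\end{prop}

We now describe the proof. It follows a Fourier mode $e^{in\theta+ikx_3}$,
whose axial wave number decreases as $k=k_0e^{-t}$. After a time $O(\log\al)$
the mode is so nearly two-dimensional that the argument of \cite{GM} applies
with polynomial constants. It is therefore enough to bound the growth
{\em rate} independently of $\alpha$, at the price of a polynomial prefactor.
The difficulty is that the column carries infinitely many neutral or weakly
damped Kelvin waves, whose frequencies are of order $\alpha$ and drift with
$k$. On these waves no relative error larger than $1/\alpha$ is allowed.

We decompose the solution according to its frequency in time, and distinguish
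regions according to the local Richardson number. Where that number is large,
we use the wave action multiplied by the sign of the Doppler-shifted frequency.
This is a viscous and time-dependent form of the argument of Miles, Howard and
Gupta \cite{Mi,How,HG}. Where it is bounded, we work in Sobolev spaces of
variable order, in which viscosity becomes a regular perturbation. That idea
comes from \cite{FS,DZ}; see \cite{GZ,JW} for analytic versions. The exterior
region is then shown to absorb action. The sign comes from the substitution of
Howard \cite{How} and from the monotonicity of the Richardson number, which is
also the key hypothesis in \cite{GS1}. For long waves, viscosity, shear and
rotation are all comparable near the axis. There we use a Mellin multiplier
that imitates a complex dilation, a tool applied to the planar problem in
\cite{LWZ}.

\medskip\noindent{\bf Remark.}
The main step is an argument by contradiction, which gives no value for $p$.
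We do not determine the optimal exponents, and we do not know whether the basin
of attraction really shrinks as $|\alpha|\to\infty$.

\section{Preliminaries}\label{sec.pre}

By reflection we may assume $\alpha\ge0$. Constants never depend on $\alpha$.

\subsection{Nearly two-dimensional perturbations}

Let $\LL_h=\Delta_h+\frac12x_h\cdot\nabla_h+1$ and
$\cK=\LL_h-\alpha(U^G,\nabla)$. With $K_{2D}$ the planar Biot--Savart kernel,
put
\[
  \cL_{\alpha,h}\omega_h=(\cK-\tfrac32)\omega_h+\alpha(\omega_h,\nabla_h)U^G_h,
  \qquad
  \cL_{\alpha,3}\omega_3=\cK\omega_3-\alpha(K_{2D}\star\omega_3,\nabla_h)g .
\]
We quote four facts from \cite{GM}. There $X^q(m)$ and $\X^q(m)$ are the
analogues of $X(m)$ and $\X(m)$ built on $L^q(\R^2)$.
\begin{itemize}
\item[(a)] For each $\alpha$, the semigroup $e^{t(L-\alpha\Lambda)}$ is bounded
on $\X(m)$ and preserves divergence-free fields (Proposition~4.1).
\item[(b)] For $q\in[1,2]$ and $0<t\le c\al^{-2}$, one has
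$\|\partial_x^\gamma e^{t(L-\alpha\Lambda)}\|_{\X^q(m)\to\X(m)}\le
Ct^{\frac12-\frac1q-\frac{|\gamma|}2}$, with $c,C$ independent of $\alpha$
(Proposition~4.2).
\item[(c)] $L-\alpha\Lambda={\rm diag}(\cL_{\alpha,h},\cL_{\alpha,3})
+\partial_3^2-x_3\partial_3-\alpha H$, where
$\|H\omega\|\le C\|\partial_3\omega\|+C\|\omega\|^{1/2}\|\partial_3\omega\|^{1/2}$
in $\X(m)$ (Proposition~4.5).
\item[(d)] The velocity satisfies $\sup_{x_3}\|u\|_{L^4(\R^2)}\le
C\|\omega\|_{X(m)^3}$ (Proposition~2.3).
\end{itemize}

\begin{lem}\label{lem.2D}
If $m\in(2,\infty]$, then for all $t\ge0$
\[
  \|e^{t\cK}\|_{L^2(m)}\le C\al,\quad
  \|e^{t\cL_{\alpha,3}}\|_{L^2_0(m)}\le C\al e^{-t/2},\quad
  \|e^{t\cL_{\alpha,h}}\|_{L^2(m)^2}\le C\al^5e^{-t}.
\]
\end{lem}

\Proof In $L^2(\infty)$ the operators $\cK$ and $\cL_{\alpha,3}$ are
skew-symmetric perturbations of $\LL_h$ which annihilate $g$ \cite{GW1}. Their
semigroups are thus contractions, of norm at most $e^{-t/2}$ on
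$L^2_0(\infty)$. Let $1<m<\infty$ and $0<\sigma<\frac{m-1}2$. Rotation
preserves the weight, so $\cK-R{\bf 1}_{r\le R}+\sigma$ is dissipative in
$L^2(m)$ for some $R$ independent of $\alpha$. Split a solution as $f_1+f_2$,
where $f_1$ carries the data and evolves under $\cK-R{\bf 1}_{r\le R}$. Then
$f_2$ solves the original equation with a source of size $C\al e^{-\sigma t}$
in $L^2(\infty)$. This gives the first bound, for all $m>1$. For the second,
take $\sigma>\frac12$ and note that $\int f_2=-\int f_1=O(e^{-\sigma t})$.

For the third we use the triangular structure found in \cite[Section~3]{GM}.
With $d=\nabla_h\cdot\omega_h$ and $y=x_h\cdot\omega_h$,
\[
  \partial_td=(\cK-1)d,\quad \partial_ty=(\cK-2)y-2d,\quad
  \partial_t\omega_h=(\cK-\tfrac32)\omega_h+\alpha\Omega\,\omega_h^\perp
  +\alpha\Omega'y\,e_\theta .
\]
By (b), $d$ and $y$ are $O(\al)$ in $L^2(m-1)$ at time $c\al^{-2}$. The term
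$\alpha\Omega\,\omega_h^\perp$ is skew and does not affect the proof of the
first bound. Applying that bound to the three equations in turn gives the
result. \QED

\begin{cor}\label{cor.low}
Let $k_*=\al^{-12}$. If $\omega_0\in\X(m)$ is divergence-free and its spectrum
in $x_3$ lies in $[-2k_*,2k_*]$, then
$\|e^{t(L-\alpha\Lambda)}\omega_0\|_{\X(m)}\le C\al^5e^{-t/2}\|\omega_0\|_{\X(m)}$.
\end{cor}

\Proof At time $t$ the spectrum lies in $|k|\le2k_*e^{-t}$. By (c) and
Bernstein's inequality, $\|\alpha H\omega\|\le C\al^{-5}e^{-t/2}\|\omega\|$.
The semigroup of $\partial_3^2-x_3\partial_3$ is a contraction, so
Lemma~\ref{lem.2D} and Gronwall's lemma apply. \QED

\subsection{The equations in a Fourier sector}

The linearized equation has solutions $\omega(x_h,t)e^{ikx_3}$ with
$k=k_0e^{-t}$. They satisfy
\begin{equation}\label{eq.mode}
  \partial_t\omega=\bigl({\rm diag}(\cL_{\alpha,h},\cK)-k^2\bigr)\omega
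  +\alpha\nabla\times(u\times G).
\end{equation}
By (d) and the inequality $\|ku\|_{L^2}\le\|\omega\|_{L^2}$, the map
$\omega\mapsto\nabla\times(u\times G)$ is bounded from $L^2(m)$ to
$L^2(\infty)$, uniformly in $k$. We may further assume that the cylindrical
components are proportional to $e^{in\theta}$, and by symmetry that $n\ge0$
and $k>0$. For $n\ge1$ we set
\begin{gather*}
  \nu=\frac1{n\alpha},\quad \beta=\frac kn,\quad h=1+\beta^2r^2,\quad
  \kappa=\frac{n\sqrt h}r,\quad a=\frac rh,\quad q=\frac gh,\\
  \lambda=\frac{r|\Omega'|}g=\frac{2\Omega}g-1,\qquad
  J=\frac{2\Omega g}{\Omega'^2},\qquad \Ri=\beta^2J .
\end{gather*}
Primes denote $\partial_r$, and $\Ri$ is the local Richardson number. With
$x=r^2/4$ and $E=e^x-1-x$, the function $J$ is a multiple of $x^2/E+x^3/E^2$.
So $J$ is decreasing. It is comparable to $r^{-2}$ near zero and to $r^4g$ at
infinity.

We introduce the frequency operator $b=i\nu\partial_t$, and
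\[
  w=\Omega(r)-b,\qquad D=w-i\nu(k^2-\LL_h),\qquad
  \cH\phi=-\frac1r(a\phi')'+\frac{n^2}{r^2}\phi .
\]
Our unknowns are $f=r\omega_r/(ik)$, $\zeta=\omega_3$, $\phi=ru_r/(in)$ and
$\psi=\beta u_3$. The equations for $x_h\cdot\omega_h$ and $\omega_3$, together
with $\nabla\cdot u=0$ and $\omega=\nabla\times u$, give
$u_\theta=-\phi'-r\psi$ and
\begin{equation}\label{eq.sys}
\begin{aligned}
  Df&=g\phi-i\nu(2\zeta-f), &\qquad D\zeta&=g(\tfrac12\phi+\psi),\\
  \cH\phi&=\zeta+\tfrac1r\bigl((1-h^{-1})f\bigr)', &
  \psi&=\beta^2h^{-1}(f-r\phi').
\end{aligned}
\end{equation}
We write $V=(f,\zeta,\phi)$ and $T=-\Delta_h$. Scalar products are antilinear
in the second argument. In $L^2(r\dd r)$ we also have
\begin{equation}\label{eq.energy}
  \zeta=T\phi-r\psi'-2\psi,\qquad
  \langle\zeta,\phi\rangle+\langle f,\psi\rangle=\|u\|^2 .
\end{equation}

We shall need the momentum equation as well. Let $\tau=\arctan(\beta r)$,
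$e_\parallel=\cos\tau\,e_\theta+\sin\tau\,e_3$ and
$e_\perp=\cos\tau\,e_3-\sin\tau\,e_\theta$. Incompressibility reads
$u_\parallel=i(ru_r)'/(\kappa r)$. With
$\ff=(i\nu^{-1}w-\Delta-\frac r2\partial_r+M)u$ and the pressure $\Pi$,
\begin{equation}\label{eq.mom}
  \ff_r-2\alpha\Omega(u_\parallel\cos\tau-u_\perp\sin\tau)+\Pi'=0,\quad
  \ff_\parallel+\alpha gu_r\cos\tau+i\kappa\Pi=0,\quad
  \ff_\perp=\alpha gu_r\sin\tau .
\end{equation}
Eliminating $\Pi$, we find
\begin{equation}\label{eq.TP}
  \frac{u_r}\kappa=\frac{\nu\sqrt{1+\lambda}\;\ff_\perp}{|\Omega'|\sqrt\Ri},\qquad
  \sqrt{1+\lambda}\;u_\perp=\frac1{\sqrt\Ri}\Bigl[u_\parallel
  -\frac{\nu\kappa}{|\Omega'|}\Bigl(\ff_r+i\Bigl(\frac{\ff_\parallel}\kappa\Bigr)'\Bigr)
  -\frac{ihq'}{r|\Omega'|}\frac{u_r}\kappa\Bigr].
\end{equation}

\subsection{The inviscid equation}

If $b$ and $\beta$ are numbers and viscosity and strain are dropped, then
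\eqref{eq.sys} gives $f=g\phi/w$ and
\begin{equation}\label{eq.ode}
  (a\phi')'=\Bigl(\frac{n^2}r+\frac{q'}w-\frac{a\Omega'^2\Ri}{w^2}\Bigr)\phi .
\end{equation}
The quantity $F=a\Im(\phi'\bar\phi)$ is the inward flux of wave action. A
solution is called {\em decaying} if it has finite energy at infinity.
Howard's substitution $\phi=w^dU$ leads to
\begin{equation}\label{eq.Howard}
  (aw^{2d}U')'=\Bigl(\frac{n^2}rw^{2d}-p_d\,w^{2d-1}
  +\bigl(d(1-d)-\Ri\bigr)a\Omega'^2w^{2d-2}\Bigr)U,
\end{equation}
where $p_d=-(1-d)q'-2d(\Omega/h)'$ is positive for $0\le d\le1$.

\begin{lem}\label{lem.inviscid}
Let $n\ge1$, $\beta\ge0$ and $b\in\R$.

\noindent{\rm(i)} Let $w=\Omega-b-i\varepsilon$ with $\varepsilon>0$, and
assume $\Omega(r_*)>b$. There is $d\in[0,\frac12)$ such that every decaying
solution of \eqref{eq.ode} satisfies
$\Im\bigl[(w/\bar w)^da(\phi'-d\,\Omega'\phi/w)\bar\phi\,\bigr]\ge0$ at $r_*$.

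\noindent{\rm(ii)} Let $b=\Omega(\bar r)$ with $\bar r>0$, and $w=\Omega-b$. No
nonzero decaying solution, continued around $\bar r$ through $\Im r>0$, is
regular at $r=0$.
\end{lem}

\Proof (i) Write $w=|w|e^{-i\vartheta}$, where $\vartheta\in(0,\pi)$ increases
with $r$. The expression in (i) is $\Im(aw^{2d}U'\bar U)$. It vanishes at
infinity, and by \eqref{eq.Howard} its derivative is
\begin{multline*}
  -\sin(2d\vartheta)|w|^{2d}\Bigl(a|U'|^2+\frac{n^2}r|U|^2\Bigr)
  -\sin((1-2d)\vartheta)\,p_d|w|^{2d-1}|U|^2\\
  -\sin((2-2d)\vartheta)\bigl(\Ri-d(1-d)\bigr)a\Omega'^2|w|^{2d-2}|U|^2 .
\end{multline*}
If $b\le0$, then $\vartheta<\pi/2$ and we take $d=0$. Otherwise put
$d(r)=1-\pi/(2\vartheta(r))$ on the half-line where $\vartheta\ge\pi/2$. The
function $\Ri-d(1-d)$ is nonnegative at the endpoint and negative at infinity.
We take for $d$ the value of $d(r)$ at one of its zeros. The two factors of
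variable sign in the last term then change sign together, so all three terms
are nonpositive.

(ii) This is the argument of \cite{Mi,GS1}. For such a solution, $F=0$ on both
sides of $\bar r$. The Frobenius exponents $d_\pm$ solve $d(1-d)=\Ri(\bar r)$.
Let $A_\pm$ be the corresponding coefficients of $\phi$. If
$d_\pm=\frac12\pm i\gamma$ with $\gamma>0$, we get $|A_+|=|A_-|$ and
$e^{\pi\gamma}|A_+|=e^{-\pi\gamma}|A_-|$, so $\phi=0$. If $0<d_+-d_-<1$, both
$A_+\bar A_-$ and $e^{-i\pi(d_+-d_-)}A_+\bar A_-$ are real, so $A_+A_-=0$. If
$\Ri(\bar r)\in\{0,\frac14\}$, one Frobenius solution contains a logarithm. The
jump of $F$ is a nonzero multiple of the squared modulus of its coefficient,
which must vanish. In all remaining cases $\phi=|w|^dU$ for $r>\bar r$, with
$U$ smooth, $0<d\le1$ and $d(1-d)=\Ri(\bar r)\ge\Ri(r)$. There $w<0$, so
\eqref{eq.Howard} becomes a real equation with a positive potential.
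Multiplying it by $\bar U$ and integrating over $(\bar r,\infty)$ gives $U=0$.
\QED

\section{The problem in a Fourier sector}\label{sec.sector}

This section contains the main estimate.

\begin{prop}\label{prop.key}
There is $p_0$ such that, for all $\alpha$ and $k_0\ne0$, every divergence-free
solution of \eqref{eq.mode} satisfies
$\|\omega(t)\|_{L^2(\infty)}\le\al^{p_0}e^{p_0t}\|\omega(0)\|_{L^2(\infty)}$.
\end{prop}

\subsection{Reductions and conventions}\label{sec.conv}

The angular sectors are orthogonal. If the proposition fails, then for each
integer $j$ there are $\alpha,n,k_0$ and a solution with
$\sup_te^{-jt}\|\omega(t)\|>\al^j\|\omega(0)\|$. All quantities now depend on
$j$, and we pass to subsequences freely. From \eqref{eq.mode},
\begin{equation}\label{eq.crude}
  \tfrac{\rm d}{{\rm d}t}\|\omega\|^2\le(C\al-n-k^2)\|\omega\|^2,
\end{equation}
so $\alpha\to\infty$. Let $\epsilon_0=\min(j,\log\alpha)$, which also tends to
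infinity. By (a) we can normalize $\sup_te^{-\epsilon_0t}\|\omega(t)\|=1$.

We call a quantity {\em negligible} if it is $O(\alpha^{-N})$ for every $N$,
and we omit negligible terms from all inequalities. The initial data are
negligible. We shall reach a contradiction by showing that
$e^{-\epsilon_0t}\omega(t)$ stays negligible. By \eqref{eq.crude} and
Corollary~\ref{cor.low}, only the times when $n+k\le\alpha^2$ and $k\ge k_*$
matter.

Suppose that the solution is negligible up to time $t_1$, and that we want to
reach time $t_2$. Choose a smooth $\epsilon(t)\ge\epsilon_0$, equal to
$\epsilon_0$ for $t\le t_2$ and to $(\log\alpha)^2$ for $t\ge t_2+\frac14$.
Multiply $\omega$ by $\exp(-\int_0^t\epsilon)$, and cut it off on
$[t_1+\alpha^{-1},t_1+2\alpha^{-1}]$ and on $[t_2+\frac12,t_2+1]$. The new
function has compact support in time. Up to a negligible source, it solves the
equations of Section~\ref{sec.pre} with $\partial_t$ replaced by
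$\partial_t+\epsilon$. We include $\epsilon$ in $D$ and in $\ff$. By parabolic
smoothing, each derivative of this function is bounded in $L^2(\infty)$ by a
power of $\alpha$. In particular $f$ and $\zeta$ are negligible for
$r\ge\log\alpha$.

It suffices to prove that $u$ is negligible on $\{r\le\log\alpha\}$ in some
Sobolev norm, possibly of negative order. By interpolation the last term of
\eqref{eq.mode} is then negligible, and so is $\omega$ by Lemma~\ref{lem.2D}.

The case $n=0$ is simple. The weight
$W=(2\Omega+\alpha^{-2})/(g+\alpha^{-2})$ satisfies $1\le W\le C\alpha^2$,
$\alpha|2\Omega-gW|\le C\sqrt W$ and $\Delta W-\frac r2W'\le CW$. Hence
$\int(|u_r|^2+|u_3|^2+W|u_\theta|^2)$ grows at most like $e^{Ct}$, which is
enough. From now on $n\ge1$. For a large constant $K_0$ and a small constant
$\beta_0$, we treat three ranges of times:
\begin{itemize}
\item[(I)] $K:=n+k\ge K_0$;
\item[(II)] $n$ is fixed, $k\le eK_0$ and $\beta\ge\beta_0/e$;
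\item[(III)] $n$ is fixed and $\beta\le\beta_0$.
\end{itemize}
If $n\to\infty$ only (I) occurs. Otherwise we cross the three ranges in turn.

\medskip\noindent{\bf Freezing time and frequency.}
We call a weight $\mathsf m(r,t,b)$ {\em slowly varying} if
$|\partial_t^i\partial_b^l\mathsf m|\le(\log\alpha)^{C_{il}}\nu^{-l/2}\mathsf m$.
Our cut-offs are built from $e^{-1/x}$, so that
$|\sigma^{(l)}|\le C_l\sigma(1+|\log\sigma|)^{2l}$. Up to negligible terms they
are slowly varying too. We identify a function of $t$ with its normalized
Gaussian wave packet transform, a function of $(t,b)$, using packets of width
$\nu^{2/5}$ in $t$ and $\nu^{3/5}$ in $b$. Integrals such as
$\int\mathsf m|u|^2$ refer to this transform and to the measure
$r\dd r\dd t\dd b$.

By Taylor's formula, the transform solves the equations with $(t,b)$
{\em frozen}, up to an error $O(\nu^{3/5})$ in $w$ and a relative error
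$O(\nu^{2/5})$ in the other coefficients. The error terms are transforms of the
same function with other packets, so they obey the same bounds after
integration against a slowly varying weight. We state estimates that tolerate
these errors pointwise in $(t,b)$. They are meant after squaring and
integrating against such a weight. In these estimates the term $\nu\epsilon$ is
part of the error in $w$.

The action identities require more accuracy. For them we use the Weyl
quantization $\Op$ in $(t,b)$, with Planck constant $\nu$, together with the
composition formula and the sharp G\aa rding inequality
\cite[Sections~18.5--18.6]{Ho}.

\subsection{Critical layers with bounded Richardson number}\label{sec.layer}

A {\em standard interval} at radius $r$ has length a small fixed multiple of
$\min(r,1/r)$. On it we measure lengths in the unit $\varsigma=\min(r,1)$, and
$\phi,\psi,w$ in the unit $\varsigma^2$. This replaces $\nu$ by
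$\nu/\varsigma^4$ in the diffusion terms and by $\nu/\varsigma^2$ in the time
derivative. The letter $P$ denotes any quantity of the form $C(K+r)^C$.

Let $\cX^s$ be the space on the line with Fourier weight
$\langle\xi\rangle^s(\langle\xi\rangle-\xi)^N$, where
$\langle\xi\rangle=(1+\xi^2)^{1/2}$. It has order $s-N$ for $\xi>0$ and $s+N$
for $\xi<0$. It is local and invariant under increasing changes of variable.
We write $\|V\|_{s,I}$ for the norm of $(f,\zeta,\phi)$ in
$\cX^{s+1}\times\cX^s\times\cX^{s+2}$ on $I$, and similarly for pairs
$(f,\zeta)$. The indices $s$ stay in a fixed bounded range, $N$ is large, and
$N_1\gg N$. The {\em inviscid system} is \eqref{eq.sys} with $D$ replaced by
$w-i\nu$ and without the term $i\nu(2\zeta-f)$.

\begin{lem}\label{lem.layer}
Let $V$ solve the frozen system with sources $E$ in its first two equations.
Let $I\Subset I'$ be standard intervals in $\{\nu^{1/4}\le r\le3\log\alpha\}$.

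\noindent{\rm(i)} If $\Ri\le R$ on $I'$ and $N\ge N(R)$, then for every $l\ge0$
\[
  \|V\|_{s,I}\le P\|E\|_{s+1,I'}+C_lP\,(1+\kappa|I|)^{-l}\|V\|_{H^{-N_1}(I')},
\]
where the exponent in $P$ does not depend on $l$.

\noindent{\rm(ii)} If moreover $r\ge1$ and $K\le\nu^{-1/10}$, then
$\|(f,\zeta)\|_{s,I}\le P\|E\|_{s+1,I'}+Pg\|\phi\|_{\cX^{s+2}(I')}$.

\noindent{\rm(iii)} If $E=0$ and $|w|+\nu\kappa^2\ge\varsigma^2/P$ on $I'$, and
$\beta\le P\varsigma$, then $\|V\|_{H^l(I)}\le P\|V\|_{H^{-N_1}(I')}$ for every
fixed $l$.

\noindent Parts {\rm(i)} and {\rm(ii)} hold for the inviscid system too, with
no upper bound on $r$.
\end{lem}

\Proof Let $r'$ be the center of $I$. With all coefficients evaluated at $r'$,
put $\kappa_1=\kappa+|I|^{-1}$, $\gamma=(\kappa_1|I|)^{-1}$,
$\beta_1=\beta+\varsigma$, and
\[
  y=\kappa_1\frac{\Omega(r')-\Omega(r)}{|\Omega'|},\qquad
  \tilde f=\frac{2\Omega\beta_1^2}{\kappa_1|\Omega'|}f,\qquad
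  \tilde\zeta=\frac h{\kappa_1^2}\zeta,\qquad
  \mu=\frac{\nu\kappa_1^3}{|\Omega'|}.
\]
Up to the sources, and to lower order terms that carry a factor $\gamma$,
system \eqref{eq.sys} becomes
\[
  \tilde D\tilde f=a_1\phi,\qquad
  \tilde D\tilde\zeta=a_2\phi+a_3\partial_y\phi+a_4\tilde f,\qquad
  A_2\phi=\tilde\zeta+a_5\partial_y\tilde f .
\]
Here $\tilde D=y_0-y-i\mu A_1$ with $y_0$ real, and $A_1,A_2$ have positive
symbols comparable to $\langle\xi\rangle^2$. Up to constants, the coefficients
$a_1,\dots,a_5$ are bounded by
\[
  \beta_1^2J,\qquad\frac{hg}{\kappa_1|\Omega'|},\qquad
  \Ri\,\frac{r|\Omega'|}{2\Omega},\qquad\frac g{2\Omega},\qquad
  \frac{r|\Omega'|}{2\Omega},
\]
hence by $C(R)$. The $y$-derivatives of all coefficients are $O(\gamma)$. The
coupling $2i\nu\zeta$ has become $O(\gamma\mu)\tilde\zeta$, which is one of the
lower order terms.

Conjugation by the Fourier weight changes $y$ into
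$y+iN\langle\xi\rangle^{-1}-is\xi\langle\xi\rangle^{-2}$. It changes the other
operators by lower order terms with a factor $C_N\gamma$. For compactly
supported $v$ we thus get
\begin{equation}\label{eq.commutator}
  -\Im\langle\tilde Dv,v\rangle_{\cX^{s+1/2}}\ge\tfrac N2\|v\|_{\cX^s}^2
  +c\mu\|v\|_{\cX^{s+3/2}}^2-C_N\gamma\mu\|v\|_{\cX^{s+1/2}}^2 .
\end{equation}
The positive terms control $\mu^{1/3}\|v\|^2_{\cX^{s+1/2}}$. In the original
units this absorbs errors in $w$ that are small compared with
$(\nu\Omega'^2)^{1/3}\ge c\sqrt\nu$, as required. We apply
\eqref{eq.commutator} to $\tilde\zeta$, and with $s+1$ to $\tilde f$, after
cutting off. The elliptic equation bounds $\phi$ in $\cX^{s+2}$. For
$N\ge N(R)$ the terms containing $a_1,\dots,a_4$ are absorbed.

Let $\mathsf n_s$ be the resulting norm, viscous part included. We obtain
$\mathsf n_s(I)\le P\|E\|_{s+1,I'}+C\gamma^{1/2}\mathsf n_{s-1/2}(I')$, where
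$C$ grows like a negative power of the relative gap between $I$ and $I'$.
Interpolation and the usual absorption on nested intervals give (i) with
$l=0$. Using the inequality $2l$ more times gives (i).

For (ii) we leave out the elliptic equation and note that
$|a_1|+|a_2|+|a_3|\le Pg$. The only cut-off errors are then viscous. Each use
of \eqref{eq.commutator} reduces them by a power of $\mu\le\sqrt\nu$, so they
are negligible. In (iii) the operator $D$ is elliptic, with a local inverse
bounded by $P$ on every $H^l$. Each cycle through \eqref{eq.sys} then gains one
derivative. \QED

In ranges (II) and (III), part (iii) also holds on discs around the axis, by
the same proof. There $wf-g\phi$ and $w\zeta-g(\frac12\phi+\psi)$ are smaller
than $V$ by a power of $\nu$, so the right-hand side of (iii) may be replaced
by a norm of $\phi$ alone.

For $r_*>0$ and a large fixed $N_2$, we define the exterior norms
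\[
  \cE'(r_*)=\sup_{I\subset[r_*,\infty)}(r/r_*)^{N_2}\|(f,\zeta)\|_{s,I},\qquad
  \cE(r_*)=\cE'(r_*)+|\phi(r_*)| .
\]

\begin{lem}\label{lem.far}
Let $K\le\nu^{-1/10}$, and let $R_1$ be so large that
$(K+R_1)^{C_0}g(R_1)\le1$ for a large constant $C_0$. Let $\cN_1$ be the norm
of $V$ in $H^{-N_1}(R_1-2,R_1+1)$. On standard intervals in $[R_1,\infty)$,
\[
  \|V\|_{s,I}\le P\cN_1,\qquad\|(f,\zeta)\|_{s,I}\le Pg\,\cN_1 .
\]
\end{lem}

\Proof Cut $\phi$ off on $(R_1-1,R_1)$, where Lemma~\ref{lem.layer}(i) bounds
$V$ by $P\cN_1$. The operator $\cH$ is coercive on the energy space. With local
elliptic estimates this gives $\|\phi\|_{\cX^{s+2}(I)}\le P(\cN_1+\cE'(R_1))$.
By Lemma~\ref{lem.layer}(ii), $\|(f,\zeta)\|_{s,I}\le Pg(\cN_1+\cE'(R_1))$.
The choice of $R_1$ allows us to absorb $\cE'(R_1)$. \QED

In range (I) much more is true. For a large constant $R_0$, define
$r_0<\dots<r_8$ by
\[
  \max(\beta,R_0\nu^{1/4})^2J(r_i)=2^{8-i}R_0 .
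\]
The gaps between these radii are comparable to $\min(r_0,1/r_0)$, and
$r_8\le C\sqrt{\log K}$. Let $\cN$ be the norm of $V$ in $H^{-N_1}(r_0,r_1)$.
The constants are chosen in the order $R_0$, $N$, $l$, $K_0$.

\begin{lem}\label{lem.short}
Given $l$, the following holds in range {\rm(I)} if $K_0$ is large.

\noindent{\rm(i)} $\|V\|_{s,I}\le K^{-l}\cN$ on $[r_1,r_8]$. If
$K\le\nu^{-1/10}$ then $\cE'(r_1)\le K^{-l}\cN$. Otherwise $V$ is negligible on
$[r_1,\log\alpha]$.

\noindent{\rm(ii)} $V$ is negligible where $\beta\le2R_0\nu^{1/4}$, and where
$|b-\Omega(0)|\ge C(r_2+\beta)^2$.
\end{lem}

\Proof Assume $K\le\nu^{-1/10}$ and take $R_1=\log K$. On standard intervals
between $r_0$ and $R_1+1$ we have $\kappa|I|\ge\sqrt K$. By
Lemma~\ref{lem.layer}(i), the norm on each of them is at most $K^{-2l}$ times
the largest norm on its neighbors. The neighbor at the right end is controlled
by Lemma~\ref{lem.far}. Taking the largest of the norms weighted by
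$(r/r_0)^{N_2}$ gives (i). If $K\ge\nu^{-1/10}$, then $\kappa|I|$ exceeds a
power of $\alpha$, and Lemma~\ref{lem.layer}(i) applies directly.

In both cases of (ii), $D$ is bounded below on $\{r\le r_2\}$ by
$C(r_2+\beta)^2$ with $C$ large. In the first case this comes from
$\nu n^2/r_2^2$, since $n$ is then large. Now
$\|\phi\|+\|\psi\|\le C(r_2+\beta)\|u\|$ on this disc. We cut off in
$(r_1,r_2)$ and use \eqref{eq.sys} and \eqref{eq.energy}. This bounds $V$ on
$\{r\le r_1\}$ by $P$ times its $H^2$ norm on the cut-off region. By (i) and
Lemma~\ref{lem.layer}(iii), $\cN\le PK^{-l}\cN$, and (ii) follows. \QED

\subsection{The exterior region absorbs action}

We consider a radius $r_*$ and a region of the $(t,b)$ plane in one of two
situations:
\begin{itemize}
\item[(A)] range (I), with $K\le\nu^{-1/10}$, $r_2\le r_*\le r_7$, and
$c(\Omega(r_0)-\Omega(r_1))\le|w(r_*)|\le P\varsigma^2$;
\item[(B)] range (II) or (III), with $r_*\ge R_1$ fixed and
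$cr_*^{-3}\le|w(r_*)|\le C$.
\end{itemize}

\begin{lem}\label{lem.flux}
Let $\sigma(t,b)\ge0$ be supported in such a region, with derivatives bounded
by $P$ in the units of Section~\ref{sec.layer}. Then
\[
  \frac1\nu\Im\bigl\langle\Op(\sigma\sgn w)\,a\phi',\phi\bigr\rangle_{L^2_t}
  \Big|_{r=r_*}\ge-\int P\,\cE(r_*)\bigl(\cE(r_*)+\varsigma^2\epsilon\,\cE'(r_*)\bigr)
  \dd t\dd b,
\]
where the integral is over a slightly larger region.
\end{lem}

\Proof Consider the frozen inviscid system on $[r_*,\infty)$, with sources $E$,
with $\phi(r_*)$ prescribed, and with $\phi$ decaying. We claim that $\cE(r_*)$
is at most $P$ times the data, with the loss of one derivative and of a fixed
power of $r$. In case (B) this is the proof of Lemma~\ref{lem.far}, with the
Dirichlet condition in place of the cut-off. In case (A), on a standard
interval starting at $r_*$, the last two terms of the potential in
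\eqref{eq.ode} are $O((\kappa|I|)^{-2})\,n^2/r$. An energy estimate therefore
bounds $V$ on the left half of that interval by $P$ times the data and the norm
on the right half. By the proof of Lemma~\ref{lem.short}(i), the latter is at
most $K^{-l}$ times the former, plus $P$ times the sources. This proves the
claim.

Thus the problem is uniquely solvable. Differentiating the equations shows that
its solution operator is a symbol in $(t,b)$ whose derivatives are bounded by
$P$, each with a further loss of the same kind. The calculus uses a fixed
number of derivatives, so these losses are covered by taking $s$ and $N_2$
large. Let $\mathcal Y(t,b)$ be the value of $a\phi'/\phi$ at $r_*$ when $E=0$.
If $w(r_*)>0$, Lemma~\ref{lem.inviscid}(i) with $\varepsilon=\nu$ gives
$\Im\mathcal Y\ge-P\nu/\varsigma^2$. If $w(r_*)<0$, there is no critical point
beyond $r_*$, and integrating $F'$ gives $|\Im\mathcal Y|\le P\nu/\varsigma^2$.

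The actual solution satisfies the quantized inviscid system. Its source
consists of the diffusion, strain and $\epsilon$ terms, which act on
$(f,\zeta)$ only. Applying the quantized solution operator we get, on the
support of $\sigma$ and in scaled units,
\[
  a\phi'(r_*)=\Op(\mathcal Y)\phi(r_*)
  +O\bigl(P\nu\varsigma^{-4}(\cE+\varsigma^2\epsilon\,\cE')\bigr).
\]
We conclude by the sharp G\aa rding inequality for $\sigma\sgn(w)\Im\mathcal Y$,
applied on time intervals of unit length. The factor $\varsigma^{-4}$
disappears because the unit of flux is $\varsigma^4$. \QED

\subsection{Wave action at large Richardson number}

Let $\delta=(\nu^{3/2}+\nu\Omega'^2)^{1/3}$ and $\rho=\delta\,\rho_*(w/\delta)$,
where $\rho_*\ge1$ is smooth and $\rho_*(x)=|x|$ for $|x|\ge2$. Put
\[
  \chi=\frac1\rho,\qquad
  \frac1\ell=\frac{|\Omega'|}\rho+\frac1{\sqrt\rho}+(1+r)^3 .
\]
For $r\le3\log\alpha$, direct computation gives
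\begin{equation}\label{eq.chi}
  |\chi'|\le C\chi\frac{|\Omega'|}\rho,\quad|\chi''|\le\frac{C\chi}{\ell^2},\quad
  \nu\le C\rho\ell^2,\qquad\hbox{and}\quad\rho\ell^2\le C\nu
  ~\hbox{ if }|w|\le2\delta .
\end{equation}
We shall use the quantities
\begin{gather*}
  |u|_\lambda^2=|u|^2+\lambda|u_\perp|^2,\qquad
  \cG^2=|\nabla u|^2+\lambda(|u_\perp'|^2+\kappa^2|u_\perp|^2),\\
  z=\frac{|\Omega'|}{\kappa\rho}u_r,\qquad
  \cU=|u|_\lambda+\frac{|u_r|}{\kappa\ell},
\end{gather*}
where $\nabla$ includes the axial derivative $ik$. Note that $\lambda\le Ch$
wherever $\Ri\ge1$. The next lemma says that, when $\Ri$ is large, the solution
oscillates on a scale much shorter than $\ell$.

\begin{lem}\label{lem.osc}
Let $\eta>0$. In ranges {\rm(I)} and {\rm(II)}, if $R_0$ is large, then on
$\{\Ri\ge R_0\}$
\[
  \int\chi|z|^2\le\eta\int\chi|u|_\lambda^2,\qquad
  \int\chi\frac{\cU^2}{\ell^2}\le\eta\int\chi\cG^2+C\int\chi(1+r)^C|u|_\lambda^2 .
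\]
These are frozen estimates, and they are local in $r$ at the scale $\ell$.
\end{lem}

\Proof Take $\eta_1$ small, and cover the part $r\ge\eta_1\ell$ of the region
by intervals $I$ of length comparable to $\eta_1\ell$. If
$\kappa\ell\ge2/\eta_1$ on $I$, both bounds hold pointwise, because
$\kappa|u|_\lambda\le C\cG$ there.

Otherwise, call a function {\em weakly small} if its averages against smooth
bumps adapted to $I$ are at most $C(\eta_1)R_0^{-1/2}$ times the quadratic mean
of $|u|_\lambda$ on $I$. We insert \eqref{eq.TP} in such an average and move
all derivatives onto the bump. Since $\ell^{-2}+\epsilon\le C\rho/\nu$, each of
$\ff_r$, $\ff_\parallel$, $\sqrt{1+\lambda}\,\ff_\perp$ contributes
$C(\eta_1)\rho|u|_\lambda/\nu$. So $z$ is weakly small. Incompressibility gives
$\ell|z'|\le C(|u|+|z|)$, and Poincar\'e's inequality on $I$ yields the first
bound.

The second bound is trivial unless $\ell(1+r)^3$ is small. In that case
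$|\Omega'|\ell/\rho\ge c\eta_1$. Hence $u_r/(\kappa\ell)$ is weakly small, and
by incompressibility so is $u_\parallel$. Moreover
$h|q'|\ell\le C(\eta_1)r|\Omega'|\sqrt\Ri$, so the second formula in
\eqref{eq.TP} shows that $\sqrt{1+\lambda}\,u_\perp$ is weakly small.
Poincar\'e's inequality gives
$\|\cU\|_I\le C\eta_1\|\ell\cG\|_I+(C\eta_1+C(\eta_1)R_0^{-1/2})\|\cU\|_I$.

On the disc $r\le\eta_1\ell$ we have $\kappa\ell\ge1/\eta_1$, so the pointwise
argument works, except for the second bound when $n=1$. In that case the region
contains a disc of fixed radius, and we may assume that $\ell$ is smaller than
this radius. Poincar\'e's inequality then compares the disc with the adjacent
annulus. \QED

\begin{lem}\label{lem.action}
Let $\Theta(r,t,b)\in[0,1]$ be a cut-off supported where $r\le3\log\alpha$ and
$\lambda\le Ch$, with $|w|\ge2\delta$ on the support of $\Theta'$. Then
\begin{align}\label{eq.action}
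  \cD:=\int\Theta\chi\bigl(\tfrac12\cG^2+\epsilon|u|_\lambda^2\bigr)\le{}&
  \int\Theta\epsilon\frac{|\chi'|}\kappa|u_r||u_\parallel|
  +C\int\Theta\chi\frac{\cU^2}{\ell^2}\\ \nonumber
  &+\frac1\nu\int\Im\langle\Op(\Theta'\sgn w)a\phi',\phi\rangle_{L^2_t}\dd r
  +\mathcal B_1+\mathcal B_2 .
\end{align}
The constant $C$ is absolute on $\{\Ri\ge1\}$. The term $\mathcal B_1$ is a
quadratic form in $\chi^{1/2}(|u|_\lambda+|z|)$ with weight
$C(|\partial_t\Theta|+(1+|w|)|\partial_b\Theta|)$. The term $\mathcal B_2$
collects the diffusion, strain, $\epsilon$ and commutator terms supported where
$\Theta'\ne0$. It contains no negative power of $\nu$.
\end{lem}

\Proof Let $\mathsf m=\Theta\chi$ and $\mathsf M=\Op(\mathsf m)$. We test
\eqref{eq.mom} against the field
\[
  v_r=\mathsf Mu_r,\qquad
  v_\parallel=\kappa^{-1}\mathsf M(\kappa u_\parallel)+i\kappa^{-1}\mathsf M'u_r,
  \qquad v_\perp=\frac{1+\lambda}{\sin\tau}\,\mathsf M(u_\perp\sin\tau),
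\]
and take the real part. This field is exactly divergence-free, so the pressure
drops out. The terms coupling $u_r$ and $u_\perp$ through $\alpha$ cancel
exactly, because $(1+\lambda)g=2\Omega$. At the level of principal symbols, the
other terms containing $\alpha$ or $w/\nu$ add up to
\[
  \Bigl(\alpha r\Omega'\mathsf m\cos\tau+\frac{w\mathsf m'}{\nu\kappa}\Bigr)
  \Re(u_\parallel\bar u_r)=\frac{(\mathsf mw)'}{\nu\kappa}\Re(u_\parallel\bar u_r)
  =-\frac{(\mathsf mw)'}{\nu r}\,a\Im(\phi'\bar\phi).
\]
The part with $\Theta'$ is the flux term in \eqref{eq.action}. The part with
$(\chi w)'$ lives where $|w|\le2\delta$, and by \eqref{eq.chi} it is at most
$C\mathsf m\,\cU^2/\ell^2$.

Each composition error replaces $\mathsf m$ by $\nu\partial_b\mathsf m$, or $w$
by $\nu$ with a time derivative on the other factor. Since
$\alpha\nu\cos\tau\le1$ and $|\partial_b\chi|\le C\chi/\rho\le C\chi/\ell^2$,
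these errors are at most $C\mathsf m\,\cU^2/\ell^2$ when $\Theta$ is not
differentiated. Otherwise they belong to $\mathcal B_1$ or $\mathcal B_2$. The
term $\epsilon u$ gives $\epsilon\mathsf m|u|_\lambda^2$ and the first term on
the right of \eqref{eq.action}.

We turn to the diffusion term $\Re\langle\nabla u,\nabla v\rangle$. To leading
order,
$v=\mathsf mu+\lambda\mathsf mu_\perp e_\perp+i\kappa^{-1}\mathsf m'u_re_\parallel$.
The first two terms give $\mathsf m\cG^2$, plus errors from the derivatives of
$\chi$, of $\lambda$ and of the frame. The frame couples $u_\perp$ to
$u_\parallel'$ with coefficient $\beta/h$, and to $u_r$ with coefficient
$O(n/r^2)$. For $r\ge1$ we have $\sqrt\lambda\,\beta/h\le C$ and
$\sqrt\lambda\,n/r\le C\kappa$. For $r\le1$ we have $\lambda\le Cr^2$. So these
errors are at most $C\mathsf m(\cG+\cU/\ell)\,\cU/\ell$. The gradient of the
third term is at most $C\mathsf m\,\cU/\ell$, by \eqref{eq.chi} and
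$|u_r'|\le C\kappa|u|$.

The composition errors in the diffusion term are smaller by a power of $\nu$.
They are regular on the axis, since the frame depends on time only through a
rotation about $e_r$ whose gradient is $O(k)$. Finally, the strain and the time
derivative of the frame couple $u_\perp$ to $u_\parallel$ with coefficient
$O(h^{-1/2})$, so they obey the same bound as the other errors. Young's
inequality gives \eqref{eq.action}. \QED

\subsection{Short waves}\label{sec.I}

We now treat range (I). By Lemma~\ref{lem.short}(ii) we may assume
$\beta\ge R_0\nu^{1/4}$ and $|b-\Omega(0)|\le P\varsigma^2$, where
$\varsigma=\min(r_0,1)$. Let $\sigma_i(r,t)$ be a function of $\Ri$ which
decreases from $1$ to $0$ as $r$ goes from $r_i$ to $r_{i+1}$. Let $\bar r(b)$
be the critical radius, with $\bar r=0$ for $b\ge\Omega(0)$ and $\bar r=\infty$
for $b\le0$. We apply Lemma~\ref{lem.action} with
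\[
  \Theta=\sigma_2(r,t)+\bigl(1-\sigma_2(r,t)\bigr)\,\sigma_6(r,t)\,
  \sigma_4(\bar r(b),t).
\]
Then $\Theta'\le0$, and the support of $\Theta'$ stays away from the critical
layer, as required in (A). Since $\Theta=1$ on $[r_0,r_1]$,
\begin{equation}\label{eq.DN}
  \int P^{-1}(1+\varsigma^2\epsilon)\,\cN^2\dd t\dd b\le\cD .
\end{equation}

Where $\Theta$ depends on $r$, the product $\kappa\ell$ is large. So
Lemma~\ref{lem.osc} holds with the weight $\Theta$. On its support we also have
$(1+r)^C|u|_\lambda^2\le K^{-1}\cG^2$. The first two terms on the right of
\eqref{eq.action} are thus at most $\cD/2$. By Lemmas~\ref{lem.layer}(iii),
\ref{lem.short}(i) and \ref{lem.flux}, the flux term and $\mathcal B_2$ are at
most $\int PK^{-2l}(1+\varsigma^2\epsilon)\cN^2$. By \eqref{eq.DN} this is a
small fraction of $\cD$. The same holds for the part of $\mathcal B_1$ outside
$[r_3,r_6]$.

On $[r_3,r_6]$, the cut-off $\Theta$ does not depend on $r$. Let
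$\mathsf d(t,b)$ be the integral of $\chi(\cG^2+\cU^2/\ell^2)$ over this
interval. We use Lemma~\ref{lem.osc} for $z$, the inequality $\chi\ell^2\le1$,
and interpolation between $H^1$ and $H^{-N_1}$. In scaled units this gives,
for some $\vartheta>0$,
\[
  \int_{r_3}^{r_6}\chi(|u|_\lambda+|z|)^2r\dd r
  \le P\,\mathsf d^{1/2}\|u\|_{L^2}
  \le P\,\mathsf d^{1-\vartheta}(K^{-l}\cN)^{2\vartheta}.
\]
The derivatives of $\Theta$ are at most $P\Theta^{1-\vartheta}$. By H\"older's
inequality and \eqref{eq.DN}, the rest of $\mathcal B_1$ is a small fraction of
$\cD$ when $l$ is large. Hence $\cD$ is negligible. So is $\cN$, and by
Lemmas~\ref{lem.far} and \ref{lem.short} so is the whole solution.

\subsection{Bounded wave numbers}\label{sec.II}

In ranges (II) and (III), $n$ is fixed and $\beta$ is bounded. We fix $R_1$ as
in Lemma~\ref{lem.far} and go through the frequencies in turn.

\medskip\noindent{\em Large frequencies.} For large $|b|$, system
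\eqref{eq.sys} gives $\|(f,\zeta)\|_{L^2(\infty)}\le C|b|^{-1}\|u\|$, while
\eqref{eq.energy} gives $\|u\|\le C\|(f,\zeta)\|_{L^2(\infty)}$. So $V$ is
negligible for $|b|\ge C$.

\medskip\noindent{\em Frequencies in a compact subset of $(0,\Omega(0))$.} Here
$\Ri$ is bounded near the critical radius $\bar r$. Lemmas~\ref{lem.layer} and
\ref{lem.far} bound $V$, in $\cX^s$ near $\bar r$ and in $H^l$ elsewhere, by a
weak norm on a fixed disc. Consequently $V$ solves the frozen system with
$D=w$ up to an error which is $o(1)$ times that weak norm. By compactness, $V$
is negligible as soon as this limiting system has no nonzero solution with the
same regularity, for any $b$ and $\beta\ge0$ in the compact set considered.

Let $V$ be such a solution. Let $\Phi$ be the continuation of
$\phi|_{r>\bar r}$ through $\Im r>0$. Its boundary value is microlocally smooth
for $\xi<0$. The difference $\phi-\Phi$ vanishes for $r>\bar r$ and solves
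\eqref{eq.ode} for $r<\bar r$. It is therefore a one-sided Frobenius series,
plus derivatives of a Dirac mass. The Fourier transform of such a distribution
has the same order as $\xi\to+\infty$ and as $\xi\to-\infty$, and the Frobenius
exponents have real part at most $1$. The regularity of order $s+N$ for
$\xi<0$ forces $\phi=\Phi$. Lemma~\ref{lem.inviscid}(ii) gives $\phi=0$. Then
$f$ and $\zeta$ are supported at $\bar r$, so they vanish for the same reason.

\medskip\noindent{\em Low frequencies.} Fix a large $R$. By the previous step,
the part of $V$ with $-C\le b\le\Omega(R+2)$ solves the equations up to a
negligible source. On $\{r\le R+1\}$ we have $w\ge c_R>0$. By
Lemmas~\ref{lem.layer}(iii) and \ref{lem.far}, $\phi$ solves there the
quantization of \eqref{eq.ode}, with $w-i\nu\epsilon$ in place of $w$, up to an
error $C_R\nu\cN_2$. Here $\cN_2$ is the norm of $\phi$ in $L^2(r\le R_1+2)$.
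The imaginary part of the potential is at most $c\nu\epsilon q'<0$, with $c$
independent of $R$. Integrating from the axis gives
\[
  \frac1\nu\Im\langle a\phi',\phi\rangle_{L^2_t}\big|_{r=R}
  \le\int(C_R-c\,\epsilon)\,\cN_2^2\dd t\dd b .
\]
By Lemmas~\ref{lem.far} and \ref{lem.flux}, the left-hand side is at least
$-\int CR^C(1+g(R)\epsilon)\cN_2^2$. We choose $R$ so that $CR^Cg(R)\le c/2$.
Since $\epsilon\ge\epsilon_0\to\infty$, this part of $V$ is negligible.

\medskip\noindent{\em High frequencies in range {\rm(II)}.} We now know that $V$
is negligible for $b\le\Omega(0)-c$, for every fixed $c>0$. We apply
Lemma~\ref{lem.action} with $\Theta=\Theta(r)$ decreasing from $1$ to $0$ on
$[R,R+1]$. The region $\{\Ri\ge R_0\}$ contains a fixed disc, on which
Lemma~\ref{lem.osc} applies. Outside this disc, $\cU/\ell\le C_R|u|$, and
$\epsilon$ absorbs the second term on the right of \eqref{eq.action}. Since
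$\Omega$ is strictly convex as a function of $r^2$, we have
$r|\Omega'|<2(\Omega(0)-\Omega)$. Hence $|\chi'|/\kappa\le2(1-c')\chi$ outside
the disc, with $c'>0$ independent of $R$. The first term is therefore at most
$(1-c')\cD$.

Because $k$ is bounded below, Lemma~\ref{lem.far} shows that $\phi$ decays
exponentially in $r$. The flux term and $\mathcal B_2$ are thus at most
$\int(C_R+Ce^{-cR}\epsilon)\cN_2^2$, and $\mathcal B_1=0$. Taking $R$ large, we
find that $\cD$ is negligible.

\medskip\noindent{\em High frequencies in range {\rm(III)}.} These are covered
by the next two lemmas, which are proved in Section~\ref{sec.app}.

\begin{lem}\label{lem.center}
There are $c_1,c_2>0$ such that, if $\beta_0$ is small, $V$ is negligible for
$-c_1\le b-\Omega(0)\le2c_2\sqrt\nu$.
\end{lem}

\begin{lem}\label{lem.upper}
If $\beta_0$ is small and $V$ is negligible outside
$c_2\sqrt\nu\le b-\Omega(0)\le C$, then $V$ is negligible.
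\end{lem}

The solution is thus negligible in all three ranges. This contradicts its
normalization and proves Proposition~\ref{prop.key}. \QED

\section{Linear stability}\label{sec.linear}

We now sum the Fourier modes. In this section the exponents of $\al$ do not
depend on $m$.

\begin{prop}\label{prop.linear}
There is an absolute constant $p_1$ such that, for $m\in(2,\infty]$,
$q\in[1,2]$, $|\gamma|\le1$ and all divergence-free $\omega_0\in\X^q(m)$,
\[
  \|\partial_x^\gamma e^{t(L-\alpha\Lambda)}\omega_0\|_{\X(m)}\le
  \frac{C\al^{p_1}e^{-t/2}}{\min(t,1)^{\frac1q-\frac12+\frac{|\gamma|}2}}
  \|\omega_0\|_{\X^q(m)},\qquad t>0 .
\]
\end{prop}

\Proof By (b) and the semigroup property, we may take $q=2$ and $\gamma=0$.

Proposition~\ref{prop.key} extends to $L^2(m)$ with a larger power of $\al$.
Indeed, the evolution \eqref{eq.mode} without its last term preserves
divergence-free fields and is bounded by Lemma~\ref{lem.2D}. The last term maps
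into the divergence-free fields of $L^2(\infty)$, so Duhamel's formula applies.

Let $t_0=c\al^{-2}$. We decompose $\omega(t_0)=\sum_{j\ge0}\omega^j$ by a smooth
dyadic partition in the axial frequency. The spectrum of $\omega^0$ lies in
$|k|\le2k_*$, and that of $\omega^j$ in $2^{j-1}k_*\le|k|\le2^{j+1}k_*$. By
(b), for every $l$,
\begin{equation}\label{eq.dyadic}
  \|\omega^j\|_{\X(m)}+\|\nabla\omega^j\|_{X(m)}\le
  C_l\al^{1+13l}2^{-jl}\|\omega_0\|_{\X(m)} .
\end{equation}

Fix $j\ge1$ and $t\le j\log2$. Up to the dilation of $x_3$, the semigroup acts
on $\omega^j$ as a Fourier multiplier $S(k_0)$. Since
$\omega_3=ik_0^{-1}\nabla_h\cdot\omega_h$, we regard $S(k_0)$ as acting on
$\omega_h$, from the weighted space $H^1(m)^2$ to $L^2(m)^3$. Its norm is at
most $(2^j\al)^C$. The same bound holds for $\partial_{k_0}S$. To see this, use
the variables $(\omega_h,k\omega_3)$, in which the divergence constraint does
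not depend on $k$. The derivative of the generator in $k_0$ preserves that
constra, and it is bounded by $(2^j\al)^C$ because $|k|\ge k_*/2$. Duhamel's
formula gives the claim.

A $C^1$ multiplier between Hilbert spaces, supported in $|k|\le\varrho$, is
bounded on $L^\infty(\R)$ with norm at most $C\sup(\|S\|+\varrho\|S'\|)$. This
follows by pairing with a unit vector and using the Cauchy--Schwarz inequality
and Plancherel's theorem. At time $j\log2$ the spectrum has reached
$|k|\le2k_*$, and Corollary~\ref{cor.low} takes over. Thus for all $t\ge0$ and
$j\ge0$,
\[
  \|e^{t(L-\alpha\Lambda)}\omega^j\|_{\X(m)}\le C(2^j\al)^{C'}e^{-t/2}
  \bigl(\|\omega^j\|_{\X(m)}+\|\nabla\omega^j\|_{X(m)}\bigr).
\]
We sum over $j$, using \eqref{eq.dyadic} with $l>C'$. \QED

\section{Nonlinear stability}\label{sec.nonlinear}

To prove Theorem~\ref{thm.main}, we repeat the fixed point argument of
\cite[Section~5]{GM} and keep track of the constants. For divergence-free
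$\omega,\tilde\omega$, the field
$B(\omega,\tilde\omega)=(\tilde\omega,\nabla)u-(u,\nabla)\tilde\omega$ is
divergence-free, and its third component has zero horizontal mean. By (d) and
H\"older's inequality,
\[
  \|B(\omega,\tilde\omega)\|_{\X^{4/3}(m)}\le
  C\bigl(\|\omega\|\,\|\nabla\tilde\omega\|+\|\nabla\omega\|\,\|\tilde\omega\|\bigr),
\]
with the norms of $X(m)$ on the right. Consider the map
\[
  \Phi(\omega)(t)=e^{t(L-\alpha\Lambda)}\omega_0
  +\int_0^te^{(t-t')(L-\alpha\Lambda)}B(\omega,\omega)(t')\dd t'
\]
on divergence-free fields, with the norm
$\|\omega\|_{\mathbb U}=\sup_{t>0}e^{t/2}(\|\omega\|+\min(t,1)^{1/2}\|\nabla\omega\|)$.
By Proposition~\ref{prop.linear} there is $C_1=C\al^{p_1}$ such that
\[
  \|\Phi(0)\|_{\mathbb U}\le C_1\|\omega_0\|,\qquad
  \|\Phi(\omega)-\Phi(\tilde\omega)\|_{\mathbb U}\le
  C_1(\|\omega\|_{\mathbb U}+\|\tilde\omega\|_{\mathbb U})
  \|\omega-\tilde\omega\|_{\mathbb U}.
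\]
If $\|\omega_0\|\le1/(8C_1^2)$, then $\Phi$ is a contraction on the ball of
radius $2C_1\|\omega_0\|$. Continuity in time and uniqueness are local
properties, and are as in \cite{GM}. This proves Theorem~\ref{thm.main} with
$p=2p_1$. \QED

\section{Appendix}\label{sec.app}

\subsection{Proof of Lemma~\ref{lem.center}}

This is a frozen estimate. Define a new radial variable $\varrho=r+O(r^3)$ by
$\varrho^2=64\pi(\Omega(0)-\Omega)$. In this subsection $T$ and the scalar
product refer to $\varrho$. We cut $V$ off at $\varrho\sim\varrho_0$, with
$\varrho_0$ small, and first ignore the cut-off errors. Let
\[
  b_1=64\pi\max(\Omega(0)-b,0),\qquad\nu_1=64\pi\nu,\qquad
  D_1=b_1-\varrho^2-i\nu_1T .
\]
The operator $A=-i(\varrho\partial_\varrho+1)$ is self-adjoint. We write
$O(A^j)$ for an operator of order $j$ in $\varrho\partial_\varrho$ with smooth
bounded coefficients. Then \eqref{eq.sys} reads
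\begin{equation}\label{eq.center}
  D_1f=16\phi+e_1,\qquad D_1\zeta=8\phi+16\beta^2f+e_2,\qquad\zeta=T\phi+e_3,
\end{equation}
where, including the errors due to freezing,
\begin{align*}
  e_1&=O(\varrho^2)\phi+O(\nu)\zeta+\bigl(\nu O(A^2)+O(c_2\sqrt\nu)\bigr)f,\\
  e_2&=\bigl(O(\varrho^2)+\beta^2O(A)\bigr)\phi+\beta^2O(\varrho^2+\nu^{2/5})f
  +\bigl(\nu O(A^2)+O(c_2\sqrt\nu)\bigr)\zeta,\\
  e_3&=O(A^2)\phi+\beta^2O(A)f .
\end{align*}

For a large fixed $N$, let
$\Gamma(\xi)=\exp\bigl(-N\,{\rm arcsinh}\frac{\xi-i/2}N\bigr)$ and
$\vartheta(\xi)=(1+\xi^2/N^2)^{-1/2}$. For real $\xi$ and $|j|\le2$,
\[
  \arg\Gamma(\xi+ij)=(\tfrac12-j)\,\vartheta(\xi)\,(1+O(N^{-2})).
\]
Let $|v|_s=\|\langle A\rangle^s|\Gamma(A)|^{1/2}v\|$, and
\[
  \cQ=b_1|\phi/\varrho|_{1/2}^2+|\phi|_{1/2}^2+\nu|T\phi|_0^2
  +\beta^2\bigl(b_1|f|_{-1/2}^2+|\varrho f|_{-1/2}^2+\nu|f/\varrho|_1^2\bigr).
\]
We claim that
\begin{equation}\label{eq.mellin}
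  \Im\bigl[\langle\Gamma(A)(D_1T-8)\phi,\phi\rangle
  -\beta^2\langle\Gamma(A)f,D_1f\rangle\bigr]\le-c\,\cQ .
\end{equation}
Indeed, $\varrho^j\Gamma(A)\varrho^{-j}=\Gamma(A+ij)$ and
$T=\varrho^{-1}(n^2+A^2)\varrho^{-1}$. So the bracket is a sum of six quadratic
forms, each of them diagonal in $A$:
\[
\begin{array}{c|c|c}
  \hbox{function}&\hbox{symbol}&\hbox{argument, up to }O(\vartheta/N^2)\\ \hline
  \phi/\varrho&b_1(n^2+\xi^2)\Gamma(\xi+i)&-\vartheta/2\\
  \phi&-(n^2+7+\xi^2+2i\xi)\Gamma(\xi)&-\pi+\vartheta/2+\arg(n^2+7+\xi^2+2i\xi)\\
  T\phi&-i\nu_1\Gamma(\xi+2i)&-\pi/2-3\vartheta/2\\
  \beta f&-b_1\Gamma(\xi)&-\pi+\vartheta/2\\
  \beta\varrho f&\Gamma(\xi+i)&-\vartheta/2\\
  \beta f/\varrho&-i\nu_1(n^2+\xi^2)\Gamma(\xi-i)&-\pi/2+3\vartheta/2
\end{array}
\]
We have $3/2<\pi/2$, and $2|\xi|/(8+\xi^2)\le\frac25\vartheta$ for large $N$.
All six arguments therefore lie in $[-\pi+c\vartheta,-c\vartheta]$, and the two
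viscous ones lie in $[-\pi+c,-c]$. As $\vartheta\ge\langle\xi\rangle^{-1}$,
this proves \eqref{eq.mellin}.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.interp}
  \sqrt\nu\,\bigl(|\phi/\varrho|_1^2+\beta^2|f|_0^2\bigr)\le C\cQ .
\end{equation}
The error $e_3$ has the same order as $T\phi$, so we first move it into the
test function. Put $\phi_0=\phi+\phi_1$ with
$\phi_1=(\varrho^2T+1)^{-1}\varrho^2e_3$. Then
$\zeta=T\phi_0+\varrho^{-2}\phi_1$. The indicial roots of $\varrho^2T+1$ are
$\pm\sqrt{n^2+1}$, so for $j=0,1,2$
\[
  |\varrho^{-j}\phi_1|_s\le C|\varrho^{2-j}\phi|_s+C\beta^2|\varrho^{2-j}f|_{s-1}.
\]
We apply \eqref{eq.mellin} to $(\phi_0,f)$ and insert \eqref{eq.center}. The
two terms $16\beta^2\langle\Gamma f,\phi_0\rangle$ cancel. What remains are the
pairings of $e_2$, $\phi_1$ and $D_1(\varrho^{-2}\phi_1)$ with $\phi_0$, and
those of $e_1$ and $\phi_1$ with $\beta^2f$. By the Cauchy--Schwarz inequality
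and \eqref{eq.interp}, each is at most
$C(\varrho_0+\beta_0+c_2+\nu^{1/10})\cQ$. For the mixed terms one uses
$|\langle\Gamma f,v\rangle|\le C|\varrho f|_{-1/2}|v/\varrho|_{1/2}$. For
example, the term $\beta^2\nu^{2/5}f$ contributes $O(\nu^{2/5-1/4})\cQ$. All
these errors are absorbed.

It remains to estimate the cut-off errors. Fix $\varrho_1\ll\varrho_0$, and
then take $c_1$ and $\beta_0$ small. For $\varrho\ge\varrho_1/4$,
Lemmas~\ref{lem.layer}(iii) and \ref{lem.far} show that $\phi$ solves
\eqref{eq.ode} with a relative error $o(1)$. The potential is at least
$n^2/(2r)$ there, and at least $(n^2+6)/r$ for $\varrho\le4\varrho_0$. So
$\phi$ is close to a multiple of the decaying solution. Comparison with
$r^{-2}$ gives
\[
  \varrho_0\sup_{\varrho\sim\varrho_0}|\phi|\le
  C\frac{\varrho_1}{\varrho_0}\,\varrho_1\sup_{\varrho\sim\varrho_1}|\phi|
  \le C\frac{\varrho_1}{\varrho_0}\,\cQ^{1/2}.
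\]
By scaling, the constants do not depend on $\varrho_0$ or $\varrho_1$. The
cut-off errors are smooth, and they contribute at most $C\cQ^{1/2}$ times the
left-hand side. They are absorbed too, so $\cQ$ is negligible, and so is $V$.
\QED

\subsection{Proof of Lemma~\ref{lem.upper}}

Here we work in space-time, and $|w|=-w\ge c_2\sqrt\nu+c\min(r^2,1)$. Let
$\cV_0=T+\frac r2\partial_r+k^2$ and $\cV=\cV_0+\epsilon$. Then
$g^{-1}Dg=w-i\nu\cV$ and $D^*=w+i\nu\cV$. For $r\le1$ set $Y=f/g$ and
$Z=\zeta/g-Y/2$. By \eqref{eq.sys},
\begin{equation}\label{eq.YZ}
  (w-i\nu\cV)Y=\phi-2i\nu Z,\qquad(w-i\nu(\cV+1))Z=\psi .
\end{equation}
For $r\ge2$ set $Y=\Op((w-i\nu\epsilon)^{-1})\phi$, and join the two
definitions by a partition of unity. Put
\[
  \cQ_1=\int|w|\Bigl(\frac{|Y'|^2}h+\frac{n^2}{r^2}|Y|^2\Bigr),\qquad
  \cQ_2=\int_{r\le1}\bigl(|w||TY|^2+g|Z|^2\bigr),
\]
and let $\cQ_1^\epsilon$ be $\cQ_1$ with the additional weight $\epsilon$.

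By Lemmas~\ref{lem.layer}(iii) and \ref{lem.far}, all local norms of $V$ on
$\{r\ge\frac12\}$ are at most $P\cQ_1^{1/2}$, with Gaussian decay for $f$ and
$\zeta$. In that region, $f-gY$ and $(w-i\nu\cV)Y-\phi$ obey the same bounds as
$f$ and $\phi$ respectively, with an extra factor $\nu$. We pair the equation
for $\zeta$ with $Y$, take the imaginary part, and use \eqref{eq.YZ} and the
fact that the second expression in \eqref{eq.energy} is real. This gives the
action identity
\begin{equation}\label{eq.krein}
  \Re\langle\zeta,\cV Y\rangle-\tfrac14\langle g\cV Y,Y\rangle
  =\int_{r\le1}g|Z|^2+O(\cQ_1).
\end{equation}

Consider first the part of the left-hand side that contains $\epsilon$. We
insert the third equation of \eqref{eq.sys} and $\phi=wY+O(\nu)$, and integrate
by parts using $a\Omega'=q-2\Omega/h$. We find
\[
  -\cQ_1^\epsilon+\int\frac\epsilon r\Bigl(\frac\Omega h\Bigr)'|Y|^2
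  +O\bigl(\sqrt\nu(\log\alpha)^C\bigr)(\cQ_1+\cQ_2)
  \le-\cQ_1^\epsilon+o(1)(\cQ_1+\cQ_2).
\]

In the part containing $\cV_0$, we may cut all functions off to $\{r\le1\}$ at
the cost of $O(\cQ_1)$. Since $n\ge1$,
\[
  \|\nabla Y\|^2\le\|Y/r\|\,\|rTY\|\le\|\nabla Y\|\,\|rTY\| .
\]
With \eqref{eq.sys} and \eqref{eq.energy} this yields
\[
  \|\nabla Y\|^2\le C(\cQ_1+\cQ_2),\qquad
  \|(\zeta-T\phi)/r\|+\|\psi/r\|\le C\beta_0^2\cQ_2^{1/2}+C\cQ_1^{1/2}.
\]
So we can replace $\zeta$ by $T\phi$, with an error at most
$C\beta_0\cQ_2+C(\beta_0)\cQ_1$.

Next we write $\phi=wY-i\nu\cV Y+2i\nu Z$. The second term contributes
$o(1)(\cQ_1+\cQ_2)$, because $\Re\langle iT\cV_0Y,\cV_0Y\rangle=0$. For the
third, pair the equation for $Z$ with $gZ$ and take the real part. This bounds
$|w|^{1/2}Z$, and then $|w|^{-1/2}\nu TZ$, in $L^2$ by
$C\|\psi/r\|+C\cQ_1^{1/2}$. So the third term is again an admissible error.

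For the first term we use the identity
\[
  \Re\langle T(wY),TY\rangle=\int w|TY|^2
  -2\int\partial_i\partial_j\Omega\;\partial_iY\,\partial_j\bar Y
  +\tfrac12\int\Delta_h^2\Omega\,|Y|^2 .
\]
Since $\partial_i\partial_j\Omega=-\delta_{ij}/(32\pi)+O(r^2)$, the right-hand
side equals
\[
  -\int|w||TY|^2+\frac1{16\pi}\|\nabla Y\|^2+O(\cQ_1).
\]
The gradient term has the wrong sign. It is cancelled exactly by
$-\frac14\langle g\cV_0Y,Y\rangle=-\frac1{16\pi}\|\nabla Y\|^2+O(\cQ_1)$. The
lower order part of $\cV_0$ costs $C(\cQ_1\cQ_2)^{1/2}+C\cQ_1$.

For small $\beta_0$, identity \eqref{eq.krein} therefore gives
$\cQ_1^\epsilon+\frac12\cQ_2\le C\cQ_1$. As $\epsilon_0\to\infty$, both $\cQ_1$
and $\cQ_2$ are negligible. \QED

\subsection{Proof of Proposition~\ref{prop.lower}}

If $u=(0,0,u_3(x_h,t))$, the nonlinear terms in \eqref{eq.omega} vanish. In
that case $|\omega|=|\nabla u_3|$ and $\partial_tu_3=(\cK-2)u_3$. Take
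$u_3(0)=rg\cos\theta$ and let $\tilde u=rg\cos(\theta-\alpha\Omega t)$. An
energy estimate gives $\|u_3-\tilde u\|_{L^2}\le C(t+\alpha^2t^3)$ for $t\le1$.

Let $\sigma\ge0$ be a cut-off to an annulus, and let $t=c|\alpha|^{-2/3}$ with
$c$ small. Then $\langle u_3,\sigma\tilde u\rangle\ge c'>0$. An integration by
parts in $r$ shows that $\|\sigma\tilde u\|_{H^{-1}}\le C/(|\alpha|t)$. Hence
$\|\nabla u_3(t)\|_{L^2}\ge c|\alpha|^{1/3}$. Every multiple of this solution is
again a solution. \QED

\end{document}
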